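\documentclass[11pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\allowdisplaybreaks
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\pa}{\partial}
\newcommand{\om}{\omega}
\newcommand{\e}{\varepsilon}
\newcommand{\ga}{\gamma}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\Z}{\mathbb Z}
\newcommand{\D}{\mathcal D}
\newcommand{\N}{\mathcal N}
\newcommand{\M}{\mathcal M}
\newcommand{\ini}{{\rm in}}
\newcommand{\br}[1]{\langle #1\rangle}
\newcommand{\ls}{\lesssim}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\sgn}{sgn}

\begin{document}

\title[Couette flow beyond the $\nu^{1/2}$ threshold]{Stability of the 2-D Couette flow with non-slip boundary condition beyond the $\nu^{1/2}$ threshold}
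\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the 2-D Navier--Stokes equations near the Couette flow $(y,0)$ in a finite channel, with non-slip boundary condition and small viscosity $\nu$. Stability has been known for perturbations of size $c\nu^{1/2}$. We prove it for perturbations of size $c\nu^{1/3}$ that are of Gevrey class $3$ in the streamwise variable and $H^3$ across the channel. More generally, Gevrey class $1/\sigma$ with $0<\sigma\le\frac13$ allows the size $c\nu^{(1-\sigma)/2}$. For perturbations that are only in $H^2$, we enlarge the admissible size to $c\nu^{1/2}|\log\nu|$. In all these regimes the Reynolds number of the boundary layer may tend to infinity.
\end{abstract}

\maketitle

\section{Introduction}

The plane Couette flow has no unstable eigenvalue at any Reynolds number \cite{Rom}, so any transition must be triggered by a perturbation of finite size. The transition threshold problem \cite{TTRD,BGM} asks how this size depends on the viscosity $\nu$:

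\smallskip
{\it For a given space $X$, find the smallest $\beta$ such that $\|u_\ini\|_X\ll\nu^\beta$ implies stability.}
\smallskip

We study this question in the channel $\Omega=\T\times I$, $I=(-1,1)$, with non-slip walls. The perturbation $u=(u^1,u^2)$ of the flow $(y,0)$ solves
\begin{equation}\label{NS}
\left\{\begin{aligned}
&\pa_tu-\nu\Delta u+y\pa_xu+(u^2,0)+u\cdot\nabla u+\nabla p=0,\qquad\nabla\cdot u=0,\\
&u(t,x,\pm1)=0,\qquad u|_{t=0}=u_\ini .
\end{aligned}\right.
\end{equation}
The known results depend strongly on the boundary condition.

\smallskip
On $\T\times\R$,
\begin{itemize}
\item $\beta\le\frac13$ in Sobolev spaces \cite{MZ,WZ1}, after the earlier bound $\frac12$ of \cite{BVW};
\item $\beta=0$ in Gevrey classes below $2$ \cite{BMV}, with intermediate exponents in \cite{LMZ}.
\end{itemize}

On $\T\times I$ with walls that allow slip,
\begin{itemize}
\item $\beta\le\frac13$ in Sobolev spaces, for the Navier-slip condition \cite{WZ2} and for a Robin condition with fixed friction \cite{HNZ};
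\item $\beta=0$ for a class of Gevrey data with the Navier-slip condition \cite{BHIW}.
\end{itemize}

On $\T\times I$ with non-slip walls,
\begin{itemize}
\item Chen, Li, Wei and Zhang \cite{CLWZ} proved stability for $\|u_\ini\|_{H^2}\le c\nu^{1/2}$;
\item their result has been extended to near-Couette flows \cite{BHILW}, monotone flows \cite{LSZ} and the infinite channel \cite{CLM}, always with the exponent $\frac12$ for the $x$-dependent part of the data.
\end{itemize}

To our knowledge, the size $\nu^{1/2}$ has not been exceeded for \eqref{NS} in any Sobolev or Gevrey space. The obstruction is the boundary layer. A perturbation of size $\e$ creates a layer of width $\nu^{1/2}$, whose own Reynolds number is $\e\nu^{-1/2}$. Bian, Grenier, Masmoudi and Zhao \cite{BGMZ} showed that this layer can be unstable for Sobolev data of size $\nu^\beta$, for every $\beta<\frac12$. Their theorem allows a force of size $\nu^N$ and assumes a spectral claim that they check numerically.

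We show that the growth inside the layer can be compensated by regularity in $x$ alone. Let $\om=\pa_yu^1-\pa_xu^2$ and $d=1-y^2$. Write $\bar g$ for the $x$-average of $g$, and $g_{\ne}=g-\bar g$.

\begin{theorem}\label{thm:G}
Let $0<\sigma\le\frac13$ and $0<\lambda\le1$. There are $\nu_0,c,c_1,C>0$, depending only on $\sigma$ and $\lambda$, with the following property. If $0<\nu\le\nu_0$, $u_\ini\in H_0^1(\Omega)$ is divergence free, and
\[
\e:=\big\|e^{\lambda|D_x|^\sigma}u_\ini\big\|_{H^3}\le c\,\nu^{\frac{1-\sigma}2},
\]
then the solution of \eqref{NS} satisfies, with $\vartheta=\frac15$,
\begin{gather}
\|u\|_{L^\infty L^\infty}+\|d\,\bar\om\|_{L^\infty L^2}+\|e^{c_1\nu^{1/3}t}d\,\om_{\ne}\|_{L^\infty L^2}+\|e^{c_1\nu^{1/3}t}d^{\frac12}u_{\ne}\|_{L^2L^2}\le C\e,\label{main1}\\
\|u_{\ne}(t)\|_{L^\infty}\le C\e\Big(\frac{\log(2+t)}{1+t}+\nu^\vartheta\Big)e^{-c_1\nu^{1/3}t}\qquad(t\ge0).\label{main2}
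\end{gather}
In particular, the choice $\sigma=\frac13$ gives stability for $\e\le c\nu^{1/3}$.
\end{theorem}

The same proof enlarges the basin of attraction in the space used in \cite{CLWZ}.

\begin{theorem}\label{thm:S}
There are absolute constants $\nu_0,c,c_1,C>0$ with the following property. If $0<\nu\le\nu_0$, $u_\ini\in H^1_0(\Omega)$ is divergence free, and
\[
\e:=\|u_\ini\|_{H^2}\le c\,\nu^{\frac12}|\log\nu|,
\]
then \eqref{main1} and \eqref{main2} hold with $\vartheta=\frac1{100}$.
\end{theorem}

Neither theorem requires the initial vorticity to vanish at the walls or the shear part of the data to be smaller than the rest. Theorem \ref{thm:G} reaches the exponent known for Sobolev data in the absence of walls. Theorem \ref{thm:S} shows that $\|u_\ini\|_{H^2}\gg\nu^{1/2}$ is not sufficient for instability, while \cite{BGMZ} indicates that the logarithm cannot be replaced by a power.

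Both sizes agree with a simple heuristic. The layer amplifies wave numbers $|k|\sim\nu^{-1/2}$ by $\exp(C\e\nu^{-1/2})$. These modes are initially of relative size $\exp(-\lambda\nu^{-\sigma/2})$ in the first case, and a power of $\nu$ in the second. We do not prove that the sizes are optimal. We also note that the weights in \eqref{main1} vanish faster at the walls than those in \cite{CLWZ}.

\section{The decomposition of the solution and key ideas of the proof}

\subsection{A general stability statement}
We write $g=\sum_kg_k(y)e^{ikx}$ and $\br{s}=\max(1,|s|)$. We let $\Delta_k=\pa_y^2-k^2$, and $\Delta_k^{-1}$ is its Dirichlet inverse. The \emph{velocity of} $g_k$ is $(\pa_y,-ik)\Delta_k^{-1}g_k$. Set
\[
\kappa_k=\nu^{\frac12}|k|,\qquad\ga_k=(\nu k^2)^{\frac13}+\nu\br k^2,\qquad\ell_k=(\nu/\br k)^{\frac13},\qquad\eta=10^{-3},\qquad\rho=d^{1-2\eta}.
\]
The norm and inner product of $L^2(I,\rho\,dy)$ are $\|\cdot\|_\rho$ and $\br{\cdot,\cdot}_\rho$. We also use
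\[
\|g\|_{1,k}^2=\|g'\|_\rho^2+\|g/d\|_\rho^2+k^2\|g\|_\rho^2,\qquad\|g_l\|_{(j)}=\sum_{i\le j}|l|^{-i}\|\pa_y^ig_l\|_{L^2}.
\]
Fix two parameters with
\begin{equation}\label{RK}
1\le R\le\nu^{-\frac16},\qquad R|\log\nu|^3\le K\le\nu^{-\frac3{16}},
\end{equation}
and put
\[
\mu_k=\big(1+R^2\min(1,\kappa_k)\big)^{\frac12},\qquad A_k^0=(1+|k|/K)^{\frac12}e^{\mu_k}.
\]
Throughout, $\nu$ is small. Implicit constants do not depend on $\nu,R,K$, the wave numbers, the time, or the constant $c_*\le1$ below. The letter $c$ denotes a small positive constant that may change.

Let $u_\ini\in H^2\cap H_0^1$ be divergence free, and let $b_\ini=\bar u^1_\ini$. Let
\[
f=\sum_{1\le|l|\le\nu^{-1/2}}f_le^{ilx}
\]
be the vorticity of some real divergence free field in $H^3\cap H_0^1$. It plays the role of the smooth part of the data. The rough part is $w_\ini=\om|_{t=0}-b_\ini'-f$. Define
\begin{align*}
\e_1&=\sum_lA_l^0\|f_l\|_{(1)},&\e_3&=\|b_\ini\|_{H^2}+\sum_lA_l^0|l|^5\|f_l\|_{(2)},\\
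\e_2&=\sum_lA_l^0|l|^{\frac12}\|f_l\|_{(2)},&\e_4&=\Big(\sum_k\|A^0_kw_{\ini,k}\|_{L^2}^2\Big)^{\frac12}+\nu^{\frac13-\eta}\e_3 .
\end{align*}
Note that $\e_1\le\e_2\le\e_3$.

\begin{proposition}\label{prop:main}
There are absolute constants $\nu_0,c_*,c_1>0$ with the following property. Assume $\nu\le\nu_0$, \eqref{RK}, and
\begin{equation}\label{small}
\e_1\le c_*R\nu^{\frac12},\qquad\e_2\le c_*K\nu^{\frac12},\qquad\e_3\le c_*\nu^{\frac13},\qquad\e_4\le c_*K^{-\frac56}\nu^{\frac12+\eta}.
\end{equation}
Then the left side of \eqref{main1} is $\ls\|b_\ini\|_{H^2}+\e_1+K^{1/2}\e_4$, and
\[
\|u_{\ne}(t)\|_{L^\infty}\ls\big(\e_1\br t^{-1}\log(2+t)+K^{\frac12}\e_4\big)e^{-c_1\nu^{1/3}t}.
\]
\end{proposition}

\subsection{The decomposition}
It is classical that \eqref{NS} has a global solution $u\in C([0,\infty);H^2)$. Its vorticity satisfies $(\pa_t+y\pa_x-\nu\Delta)\om=-u\cdot\nabla\om$.

\emph{The shear and the interior wave.} Let $b$ solve $\pa_tb=\nu b''$ with $b(t,\pm1)=0$ and $b(0)=b_\ini$. Then $\|b\|_{H^2}\ls\|b_\ini\|_{H^2}$ and $\|b-b_\ini\|_{L^2}\le\nu t\e_3$. Put $V=y+b$, $V_0=y+b_\ini$, and
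\[
\om_l^I=\zeta_lf_le^{-iltV_0}=:H_le^{-ilty},\qquad\zeta_l=e^{-\nu l^2t^3/3}.
\]
Let $u^I$ be the velocity of $\om^I$.

\emph{The boundary layer.} For $k\ne0$, the \emph{corrector with slip $a^\pm(t)$} is the solution $\varpi\in C_tL^2$ of
\begin{equation}\label{corr}
(\pa_t+iky-\nu\Delta_k)\varpi=0,\qquad\varpi|_{t=0}=0,\qquad\pa_y\Delta_k^{-1}\varpi(t,\pm1)=a^\pm(t).
\end{equation}
For $k=0$ it is $\varpi=\pa_y\Pi$, where $\pa_t\Pi=\nu\Pi''$, $\Pi|_{t=0}=0$ and $\Pi(t,\pm1)=a^\pm$. In this case its velocity is defined to be $(\Pi,0)$. Let $\om^B_l$ be the corrector with slip $-u_l^{I,1}(t,\pm1)$, and let $u^B_l$ be its velocity. The approximate solution is
\[
\om^L=\om^I+\om^B,\qquad u^L=u^I+u^B,\qquad u^L|_{y=\pm1}=0 .
\]

\emph{The remainder.} Let $w$ solve the linear problem
\[
(\pa_t+y\pa_x-\nu\Delta)w=-u\cdot\nabla\om-(\pa_t+y\pa_x-\nu\Delta)\om^I,\qquad w|_{y=\pm1}=0,\qquad w|_{t=0}=w_\ini .
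\]
The right side lies in $C_tL^2$, so $w$ and $\pa_xw$ lie in $C_tL^2\cap L^2_{t,\rm loc}H_0^1$. Let $v^w$ be the velocity of $w$. Define $\om^c$, $v^c$ and $v$ by
\[
\om=b'+\om^L+w+\om^c,\qquad u=(b,0)+u^L+v,\qquad v=v^w+v^c.
\]
Then $\om_k^c$ is the corrector with slip $-v_k^{w,1}(t,\pm1)$, and $v_k^c$ is its velocity. For $k\ne0$ this is immediate. For $k=0$, the function $(\pa_t-\nu\pa_y^2)v_0^{w,1}+\overline{u^2\om}$ does not depend on $y$. Its integral over $I$ vanishes, because $\int v_0^{w,1}dy=0$, $w_0(\pm1)=0$ and $\overline{u^2\om}=\pa_y\overline{u^1u^2}$. Thus $v_0^{w,1}$ and $\bar u^1-b$ solve the same forced heat equation, which gives the claim.

The equation for $w$ can now be written as
\begin{equation}\label{eq:w}
(\pa_t+V\pa_x-\nu\Delta)w=-F,\qquad F=F^0+F^1+F^2+F^3+F^4,
\end{equation}
where
\begin{align*}
F^0&=(\pa_t+V\pa_x-\nu\Delta)\om^I+b\pa_x\om^B+u^L\cdot\nabla(b'+\om^L),\\
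F^1&=u^L\cdot\nabla w,\\
F^2&=v\cdot\nabla(b'+\om^I),\\
F^3&=v\cdot\nabla\om^B+(b\pa_x+u^L\cdot\nabla)\om^c,\\
F^4&=v\cdot\nabla(w+\om^c).
\end{align*}

\subsection{Key ideas and structure of the paper}
Several ingredients come from earlier work. The splitting into a Navier-slip part and Airy correctors is from \cite{CLWZ}; see \cite{BH} for a detailed linear study of the layer. The interior wave $\om^I$ and the use of the transport structure at early times are from \cite{WZ2}. They were combined with boundary correctors for the Robin problem in \cite{HNZ}. Our Fourier multiplier is a variant of those in \cite{BVW,MZ,WZ1}. Tangential Gevrey regularity is a known remedy for boundary layer instability on finite time intervals \cite{GMM}.

Three further points make it possible to go beyond $\nu^{1/2}$.

First, the self-interaction of the layer has size $\e^2\nu^{-1/4}$ in $L^2$. This is too large for a remainder when $\e=\nu^{1/3}$. In the norm $\|\cdot\|_\rho$ its size is only $\e^2\nu^{-\eta/2}$, and the strict concavity of $\rho$ keeps the energy estimate coercive.

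Second, in this norm the layer amplifies the mode $k$ by at most $e^{\mu_k}$. We pay for this with a weight that decreases in time. Regularity in $x$ alone is not preserved by the term $u^{L,2}\pa_yw$. However, the logarithm of our weight has Lipschitz constant $O(K^{-1}+\nu^{1/6})$ in $k$, and this is small enough for the viscosity to absorb the commutator.

Third, the multiplier that yields inviscid damping is not smooth in $k$ and destroys the transport structure. We therefore switch it on gradually, with the factor $\min(1,t/K)$, as $u^L$ decays.

Section \ref{sec:corr} states pointwise kernel bounds for the correctors. Section \ref{sec:app} treats the approximate solution, and Section \ref{sec:st} the space-time estimates of the remainder. Section \ref{sec:nl} proves Proposition \ref{prop:main} and the theorems. The kernel bounds are proved in Section \ref{sec:airy}, and some elementary inequalities are collected in the Appendix.

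\section{Kernel estimates for the boundary layer corrector}\label{sec:corr}

We write $z_\pm=1\mp y$, so that $d\le2z_\pm$. We always put $h=(\nu\tau)^{1/2}$. Functions of time are extended by zero to $t<0$, and $*$ is convolution in time. For $k\ne0$,
\begin{equation}\label{slip}
\pa_y\Delta_k^{-1}\varpi(\pm1)=\pm\int_I\mathsf g_k(z_\pm)\varpi\,dy,\qquad\mathsf g_k(z)=\frac{\sinh k(2-z)}{\sinh2k}.
\end{equation}

\begin{proposition}\label{prop:corr}
There is $c_0\in(0,1]$ such that, for every $k\in\Z$, a corrector with continuous slip $a=(a^+,a^-)$ is given by $\varpi=\pa_y\Pi$, where
\begin{equation}\label{rep}
\Pi(t,y)=\sum_\pm\int_0^te^{\mp ik\tau}Q_k^\pm(\tau,z_\pm)\,\alpha^\pm(t-\tau)\,d\tau,\qquad\alpha=a+\N_k*a .
\end{equation}
Here $\N_k$ is a $2\times2$ matrix with $\N_0=0$. For $0<z\le2$ and $j=0,1,2$,
\begin{align}
|\pa_z^jQ_k^\pm|&\ls\tau^{-1}e^{-c_0\ga_k\tau}h^{-j}e^{-cz/h},\label{Q1}\\
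|Q_k^\pm|&\ls\tau^{-1}e^{-c_0\ga_k\tau}\big((z/h)e^{-cz/h}+|k|h\big),\label{Q2}\\
|\N_k|&\ls\tau^{-1}e^{-c_0\ga_k\tau}\br k^{-1}h.\label{Q3}
\end{align}
For $k\ne0$ and $\delta=(\nu/\ga_k)^{1/2}$, we also have
\begin{equation}\label{Q4}
\Big|\int_0^\infty\pa_z^jQ_k^\pm\,d\tau\Big|\ls\delta^{-j}e^{-cz/\delta}.
\end{equation}
If $k\ne0$ and $a$ is locally Lipschitz with $a(0)=0$, then the corrector exists and lies in $C_tL^\infty$.
\end{proposition}

Fix $\tau$, put $Q=Q_k^\pm(\tau,z_\pm)$, and let $U$ be the velocity of $\pa_yQ$. For $k=0$ we take $U=(Q,0)$. By \eqref{Q1}, \eqref{Q2} and Lemma \ref{lem:ell},
\begin{equation}\label{U}
\begin{aligned}
\tau e^{c_0\ga_k\tau}|U|&\ls(z_\pm/h)e^{-cz_\pm/h}+|k|h,&\tau e^{c_0\ga_k\tau}|U^2|&\ls|k|\min(d,h),\\
\tau e^{c_0\ga_k\tau}\|U^2\|_{1,k}&\ls|k|h^{1-\eta},&\tau e^{c_0\ga_k\tau}\|d^s\pa_y^jQ\|_\rho&\ls h^{s+1-j-\eta}\quad(s\ge0).
\end{aligned}
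\end{equation}

\section{Estimates of the approximate solution}\label{sec:app}

In this section $1\le|l|\le\nu^{-1/2}$. Thus $\ga=\ga_l$ satisfies $\nu^{1/3}\le(\nu l^2)^{1/3}\le\ga\le2(\nu l^2)^{1/3}\le2$. Let
\[
e_*(t)=e^{c_0\nu^{1/3}t/8},\qquad\mathsf p(t)=\br t^{-1}\log(2+t).
\]
We measure the layer by
\begin{align*}
S_{l,\eta/2}&=\nu^{\frac\eta2}e_*\big(\|\om_l^B\|_\rho+\|d\pa_y\om_l^B\|_\rho\big),\\
S_{l,1/4}&=\nu^{\frac14}e_*\|d\pa_y\om_l^B\|_{L^2},\\
S_{l,1/2}&=\nu^{\frac12}e_*\big(\|\om_l^B\|_{L^\infty}+\|d^{\frac12}\pa_y\om_l^B\|_{L^2}\big).
\end{align*}

\begin{lemma}\label{lem:app}
For $j=1,2$ and $\beta\in\{\frac\eta2,\frac14,\frac12\}$,
\begin{align}
\|H_l\|_{(j)}&\ls e^{-\ga t}\|f_l\|_{(j)},\qquad\|d\om_l^B\|_{L^2}\ls e_*^{-1}\|f_l\|_{(1)},\label{H}\\
\|u_l^L\|_{L^\infty}&\ls\mathsf p\,e_*^{-2}|l|^{-\frac12}\|f_l\|_{(1)},\qquad\|u_l^{L,2}\|_{L^\infty}\ls\br t^{-1}\mathsf p\,e_*^{-2}|l|^{-\frac12}\|f_l\|_{(2)},\label{uL}\\
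\|\br t^{\frac12+\frac\beta4}S_{l,\beta}\|_{L^2_t}&\ls|l|^{-\frac12}\|f_l\|_{(1)}.\label{S}
\end{align}
In particular, $\|S_{l,\beta}\|_{L^1_t}\ls|l|^{-1/2}\|f_l\|_{(1)}$.
\end{lemma}

\begin{proof}
We normalize $|l|^{-1/2}\|f_l\|_{(1)}=1$.

\smallskip
{\bf Step 1.} The interior wave.

We have $\|b_\ini\|_{H^2}\le\ga$ and $\|g_l\|_{L^\infty}\ls|l|^{1/2}\|g_l\|_{(1)}$. Hence $\|H_l\|_{(j)}\ls\br{\ga t}^2\zeta_l\|f_l\|_{(j)}$, which gives the first bound in \eqref{H}.

Let $G$ be the Green function in \eqref{green}, and let $\mathcal G$ be one of $lG$, $\pa_yG$, $\pa_{y'}G$. Then
\[
\Big|\int_I\mathcal G(y,y')g_l(y')e^{-ilty'}dy'\Big|\ls\br t^{-1}|l|^{-\frac12}\|g_l\|_{(1)}.
\]
For $t\le1$ this is the Cauchy--Schwarz inequality. For $t\ge1$, integrate by parts on each side of $y'=y$. Since $G$ is continuous and vanishes at $y'=\pm1$, we also have
\[
u_l^{I,2}=-t^{-1}\int_I(\pa_{y'}G\,H_l+G\,H_l')e^{-ilty'}dy'.
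\]
Therefore
\[
\|u^I_l\|_{L^\infty}\ls\br t^{-1}e^{-\ga t},\qquad\|u_l^{I,2}\|_{L^\infty}\ls\br t^{-2}e^{-\ga t}|l|^{-\frac12}\|f_l\|_{(2)}.
\]

{\bf Step 2.} The slip.

Let $a^\pm=-u_l^{I,1}(t,\pm1)$. Then $a(0)=0$, because $f$ comes from a non-slip field. Let $\alpha$ be as in \eqref{rep}, and put $\tilde a^\pm=e^{\pm ilt}a^\pm$ and $\tilde\alpha^\pm=e^{\pm ilt}\alpha^\pm$. We claim that
\begin{equation}\label{alpha}
|\alpha(t)|\ls\br t^{-1}e^{-c_0\ga t/2},\qquad\|\br te_*\pa_t\tilde\alpha\|_{L^2_t}\ls1.
\end{equation}
By \eqref{slip},
\[
\pa_t\tilde a^\pm=-\nu l^2t^2\tilde a^\pm\pm i\zeta_l\int_I\Phi\,e^{-ilt(V_0\mp1)}V_0'\,dy,\qquad\Phi=\frac{l(V_0\mp1)\mathsf g_l(z_\pm)f_l}{V_0'}.
\]
The function $\Phi$ vanishes at both walls, and $\|\Phi\|_{(1)}\ls\|f_l\|_{(1)}$. Plancherel's formula in the variable $V_0$ shows that $\br t$ times the integral is bounded in $L_t^2$. The first term is $O(\ga\br t^{-1}e^{-\ga t/2})$. So \eqref{alpha} holds with $a$ in place of $\alpha$.

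Next, \eqref{Q3} and $\nu\le\ga^3$ give
\[
|l|\,\|\tau^je^{3c_0\ga\tau/4}\N_l\|_{L^1}\ls\ga^{1-j}\qquad(j=0,1).
\]
Thus $|\N_l*a|\ls\ga e^{-3c_0\ga t/4}$, which gives the first bound in \eqref{alpha}. The derivative of $e^{\pm ilt}\N_l*a$ is $\ls|\N_l|*(|l||a|+|\pa_t\tilde a|)$. The second bound now follows from Young's inequality, using $\br t\le\tau+\br{t-\tau}$, $\|e_*a\|_{L^2}\ls1$ and $\|\br te_*a\|_{L^2}\ls\ga^{-1/2}$.

\smallskip
{\bf Step 3.} The velocity of the layer.

By \eqref{U}, the function $e^{c_0\ga\tau/2}|U|$ is $O(\tau^{-1})$ and has bounded integral in $\tau$, uniformly in $y$. Splitting \eqref{rep} at $\tau=t/2$, we get $|u_l^B|\ls\mathsf p\,e^{-c_0\ga t/2}$. Moreover,
\[
|u_l^{B,2}|\ls\kappa_le^{-c_0\ga t/2}\int_0^t\tau^{-\frac12}\br{t-\tau}^{-1}d\tau\ls\ga^{\frac32}\br t^{\frac12}\mathsf p\,e^{-c_0\ga t/2}\ls\br t^{-1}\mathsf p\,e^{-c_0\ga t/4}.
\]
This proves \eqref{uL}. The second bound in \eqref{H} follows from \eqref{U} with $s=\frac12$ and $j=1$.

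\smallskip
{\bf Step 4.} The vorticity of the layer.

In \eqref{rep}, write $\tilde\alpha(t-\tau)=(\tilde\alpha(t-\tau)-\tilde\alpha(t))+\tilde\alpha(t)$ and integrate over all $\tau>0$. In each norm that occurs in $S_{l,\beta}$, the corresponding profile $h^{-j}e^{-cz/h}$ has size $O(h^{-2\beta})$. Hence \eqref{Q1} and \eqref{Q4} give
\begin{equation}\label{diff}
S_{l,\beta}\ls e_*(t)\int_0^\infty\tau^{-1-\beta}e^{-c_0\ga\tau}|\tilde\alpha(t-\tau)-\tilde\alpha(t)|\,d\tau+e_*(t)\ga^\beta|\tilde\alpha(t)|.
\end{equation}
Let $\tau_0=\frac12\br t^{1/2}$, and let $\M$ be the Hardy--Littlewood maximal operator. For $\tau\le\tau_0$, the integrand times $e_*(t)$ is $\ls\tau^{-\beta}\br t^{-1}\M(\br\cdot e_*\pa_t\tilde\alpha)(t)$. By \eqref{alpha}, the remaining terms are $\ls\br t^{-1}\tau_0^{-\beta}+\br t^{-1-\beta}\log(2+t)$. Thus
\[
S_{l,\beta}\ls\br t^{-\frac{1+\beta}2}\M(\br\cdot e_*\pa_t\tilde\alpha)+\br t^{-1-\frac\beta2},
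\]
and \eqref{S} follows from the $L^2$ bound for $\M$.
\end{proof}

The field $u^L$ vanishes at the walls, with $\pa_yu^{L,2}=-\pa_xu^{L,1}$ and $\pa_yu^{L,1}=\om^L+\pa_xu^{L,2}$. Hence
\begin{equation}\label{ud}
\begin{aligned}
\|u_l^{L,2}/d\|_{L^\infty}&\ls\mathsf p\,e_*^{-2}|l|^{\frac12}\|f_l\|_{(1)},\\
\|u_l^{L,1}/d\|_{L^\infty}&\ls\nu^{-\frac12}e_*^{-1}S_{l,1/2}+e_*^{-2}|l|^{\frac12}\|f_l\|_{(1)}.
\end{aligned}
\end{equation}

\begin{lemma}\label{lem:F0}
We have $\int_0^\infty e_*\sum_kA_k^0\|F_k^0\|_\rho\,dt\ls\nu^{\frac13-\eta}\e_3$.
\end{lemma}

\begin{proof}
A direct computation shows that $(\pa_t+ilV-\nu\Delta_l)\om_l^I$ equals
\[
\zeta_le^{-iltV_0}\big[il(b-b_\ini)f_l+\nu l^2t^2(V_0'^2-1)f_l+i\nu lt(2V_0'f_l'+b_\ini''f_l)-\nu\Delta_lf_l\big].
\]
Its $L^2$ norm is $\ls\zeta_ll^2\|f_l\|_{(2)}\nu(\br t^2\e_3+\br t)$. So it contributes $O(\nu^{1/3}\e_3)$.

For the products we use $A^0_{l+m}\le A_l^0A_m^0$. We have $\|\pa_y\om_m^I\|_{L^2}\ls|m|\br t\|H_m\|_{(1)}$. By \eqref{uL}, the term $u^L\cdot\nabla(b'+\om^I)$ therefore contributes
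\[
\ls\e_3^2\int_0^\infty\mathsf p\,e_*^{-1}dt\ls\e_3^2|\log\nu|^2 .
\]
Finally, write $u^{L,2}\pa_y\om^B=(u^{L,2}/d)\,d\pa_y\om^B$. By \eqref{ud} and \eqref{S} with $\beta=\eta/2$, the term $(b\pa_x+u^L\cdot\nabla)\om^B$ contributes $O(\e_3^2\nu^{-\eta/2})$. Since $\e_3\le\nu^{1/3}$, the lemma follows.
\end{proof}

\section{Space-time estimates of the remainder}\label{sec:st}

\subsection{The weight}
The growth rate caused by the layer will be controlled by
\[
r_B=(R\nu^{\frac12})^{-1}\sum_lA_l^0|l|^{\frac12}(S_{l,1/2}+S_{l,1/4}),\qquad r_B^+(t)=\sup_{\tau>0}\frac1\tau\int_t^{t+\tau}r_B .
\]
For $t\ge0$ we have $\br t^{9/16}r_B^+\ls\M(\br\cdot^{9/16}r_B)$. Hence \eqref{S} and \eqref{small} give $\|r_B^+\|_{L^1(0,\infty)}\ls c_*$. Set
\[
r=\tfrac13\Big(K^{-1}{\bf1}_{t\le K}+\nu^{\frac13}e^{-\nu^{1/3}t}+r_B^+/\|r_B^+\|_{L^1(0,\infty)}\Big),
\]
omitting the last term if $r_B=0$. Then $\int_0^\infty r\le1$, and $r_B\le r_B^+\ls c_*r$ almost everywhere. With $0<c_1\le c_0/8$ to be fixed, define
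\[
A_k(t)=(1+|k|/K)^{\frac12}\exp\Big(\mu_k\int_t^\infty r+c_1\nu^{\frac13}(t-K)_+{\bf1}_{k\ne0}\Big).
\]
Since $\mu$ is subadditive,
\begin{equation}\label{A1}
A_k\le e_*A_k^0,\qquad A_{l+m}\le e_*A_l^0A_m,\qquad A_k(t)\le e^{c_0\ga_k\tau/8}A_k(t-\tau)\quad(0\le\tau\le t).
\end{equation}
As a function of a real variable, $\mu$ satisfies $|\pa_k\mu_k|\le\min(R^2\nu^{1/2},R/|k|)$. Also $R^2\nu^{1/2}\le\nu^{1/6}$. Considering $|m|\le2|l|$ and $|m|>2|l|$ separately, we obtain
\begin{equation}\label{A2}
|A_{l+m}-A_m|\ls|l|\min\big(K^{-1}+\nu^{\frac16},\,R/\br m\big)A_l^0A_m\qquad(t\le K).
\end{equation}
For a sequence $\mathsf x=(\mathsf x_k)$ and functions $g,\tilde g$ on $\Omega$, we write
\[
|\mathsf x|_A^2=\sum_kA_k^2|\mathsf x_k|^2,\qquad(g,\tilde g)_A=\sum_kA_k^2\br{g_k,\tilde g_k}_\rho,\qquad\|g\|_A^2=(g,g)_A .
\]

\subsection{Energy estimate with Navier-slip boundary condition}
Let $n_k=\|w_k\|_\rho$ and $\chi_k=\min(1,d/\ell_k)$. Let $W_k=\chi_k\rho^{1/2}w_k$, extended by zero to $\R$. Let $M_k$ be the Fourier multiplier on $\R$ with the real, uniformly bounded symbol
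\[
M_k(t,\xi)=\sgn(k)\arctan(\ell_k\xi)+\sum_{l\ne k}\br l^{-4}\sgn(k-l)\arctan\frac{\xi+lt}{\br k}.
\]
Put $J_kw_k=\rho^{-1/2}\chi_kM_kW_k$. The operator $J_k$ is self-adjoint and uniformly bounded on $L^2(\rho\,dy)$. Let
\[
\theta=\min(1,t/K),\qquad\theta_k=\theta\quad(k\ne0),\qquad\theta_0=\theta e^{-\nu^{1/3}t}.
\]
Our test function is $\varphi_k=w_k+c_2\theta_kJ_kw_k$, with $c_2$ small. Writing $\|g\|_{-1,k}=\|(\br k^2-\pa_y^2)^{-1/2}g\|_{L^2(\R)}$, we define
\begin{align*}
\mathcal I_k&=\sum_l\br l^{-4}|k-l|\br k\,\|e^{ilty}W_k\|_{-1,k}^2,\\
\D_k&=A_k^2\big(\nu\|w_k\|_{1,k}^2+r\mu_kn_k^2+\theta\ga_kn_k^2+\theta_k\mathcal I_k\big),\qquad\D=\sum_k\D_k,\\
Z^2&=Z(T)^2=\sup_{t\le T}|n|_A^2+\int_0^T\D\,dt .
\end{align*}
By the regularity of $w$, the quantity $Z(T)$ is finite and continuous in $T$. From now on, time integrals are over $[0,T]$.

\begin{proposition}\label{prop:energy}
If $c_2$, then $c_1$, and then $c_*$ are chosen small enough, then
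\begin{equation}\label{energy}
Z^2\ls\e_4^2+\int|\re(F,\varphi)_A|\,dt .
\end{equation}
Moreover, $\|\varphi_k\|_\rho\ls n_k$ and $\nu\|\varphi/d\|_A^2\ls\D$. For $g\in H_0^1(I)$ and $l\ne k$,
\begin{equation}\label{dual}
A_k|\br{ge^{-ilty},\varphi_k}_\rho|\ls\br l^2\theta_k^{-\frac12}\|g\|_{1,k}\D_k^{\frac12}.
\end{equation}
\end{proposition}

\begin{proof}
By \eqref{eq:w} and \eqref{coercive},
\begin{equation}\label{basic}
\tfrac d{dt}n_k^2+c\nu\|w_k\|_{1,k}^2\le-2\re\br{F_k,w_k}_\rho .
\end{equation}
Let $\mathcal Q_k=\br{J_kw_k,w_k}_\rho=\br{M_kW_k,W_k}$. Then
\begin{align*}
\tfrac d{dt}\mathcal Q_k={}&\br{(\pa_tM_k-k\pa_\xi M_k)W_k,W_k}-2\re\br{ikbW_k,M_kW_k}\\
&+2\nu\re\br{\Delta_kw_k,J_kw_k}_\rho-2\re\br{F_k,J_kw_k}_\rho .
\end{align*}

The first term equals $-\mathcal I_k-|k|\ell_k\|(1-\ell_k^2\pa_y^2)^{-1/2}W_k\|_{L^2}^2$. We have $\|W_k'\|_{L^2}\ls\|w_k\|_{1,k}$ and $\|(1-\chi_k)w_k\|_\rho\le\ell_k\|w_k/d\|_\rho$. Hence
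\[
n_k^2\ls\|(1-\ell_k^2\pa_y^2)^{-\frac12}W_k\|_{L^2}^2+\ell_k^2\|w_k\|_{1,k}^2 .
\]
Since $|k|\ell_k=(\nu k^2)^{1/3}$ and $|k|\ell_k^3\le\nu$, the first term is at most
\[
-\mathcal I_k-c(\nu k^2)^{\frac13}n_k^2+C\nu\|w_k\|^2_{1,k}.
\]

For the second term, extend $b$ by zero to a Lipschitz function on $\R$. The multiplier $\arctan(\xi/N)$ has a kernel of modulus $e^{-N|y|}/(2|y|)$. So its commutator with $b$ has norm at most $\|b'\|_{L^\infty}/N$. The second term is therefore
\[
\ls\e_3|k|(\br k^{-1}+\ell_k)n_k^2\ls c_*(\nu k^2)^{\frac13}n_k^2 .
\]

For the third term, $|\chi_k'|+\chi_k/d\ls\ell_k^{-1}$ gives
\begin{equation}\label{J1}
\|J_kw_k\|_{1,k}\ls\|w_k\|_{1,k}+\ell_k^{-1}n_k .
\end{equation}
Since $\rho J_kw_k\in H_0^1$, we may integrate by parts. The third term is then $\ls\nu\|w_k\|_{1,k}(\|w_k\|_{1,k}+\ell_k^{-1}n_k)$, where $\nu\ell_k^{-2}=(\nu\br k^2)^{1/3}$. By Young's inequality,
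\[
\tfrac d{dt}\mathcal Q_k+\mathcal I_k+c(\nu k^2)^{\frac13}n_k^2\le C\nu\|w_k\|_{1,k}^2+C\nu^{\frac13}{\bf1}_{k=0}n_k^2-2\re\br{F_k,J_kw_k}_\rho .
\]

Now differentiate $\sum_kA_k^2(n_k^2+c_2\theta_k\mathcal Q_k)$, which is comparable to $|n|_A^2$. The derivative of $A_k^2$ contains the damping term $-2r\mu_kA_k^2$. We have $|\pa_t\theta_k|+\nu^{1/3}\theta_0\ls r$. So for small $c_2$, all errors coming from $\theta_k\mathcal Q_k$ are absorbed by this damping and by \eqref{basic}. The growth rate $c_1\nu^{1/3}$ of $A_k$ occurs only when $k\ne0$ and $\theta=1$, and it is absorbed if $c_1\ll c_2$. This proves \eqref{energy}.

The bounds on $\varphi$ follow from the boundedness of $J_k$ and from \eqref{J1}. Finally,
\begin{equation}\label{dual0}
|\br{ge^{-ilty},w_k}_\rho|+|\br{ge^{-ilty},J_kw_k}_\rho|\ls\|g\|_{1,k}\big(\|e^{ilty}W_k\|_{-1,k}+\ell_k^2\|w_k\|_{1,k}\big).
\end{equation}
To see this, pair $\rho^{1/2}g$ with $e^{ilty}W_k$, and $\chi_k\rho^{1/2}g$ with $e^{ilty}M_kW_k$, on the line. The remaining part $(1-\chi_k)w_k$ is supported in $\{d\le\ell_k\}$ and contributes at most $\ell_k^2\|g/d\|_\rho\|w_k/d\|_\rho$. As $\ell_k^2\le\nu^{1/2}$, \eqref{dual0} implies \eqref{dual}.
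\end{proof}

\subsection{Bounds on the velocity and on the corrector}
For $k\ne0$, put
\[
\Gamma_k(\tau)=\tau^{-1}(\ga_k\tau)^{\frac18}e^{-c_0\ga_k\tau/2},\qquad n_k^*=n_k+\Gamma_k*n_k,\qquad Y_k=\|v_k^2\|_{1,k}.
\]
Put also $n_0^*=Y_0=0$.

\begin{lemma}\label{lem:v}
For $k\ne0$ and $0\le s\le\frac34$,
\begin{equation}\label{v1}
\|d^{-s}v_k^2\|_{L^\infty}\ls|k|^{s-\eta}n_k^*,\qquad|k|\|d\om_k^c\|_\rho\ls\min(1,\kappa_k)^{\frac12}n_k^* .
\end{equation}
The following space-time estimates hold:
\begin{gather}
\int\big(\nu^{\frac13}|n^*|_A^2+\theta|Y|_A^2\big)dt\ls Z^2,\qquad\int r_B|\mu^{\frac12}(n+n^*)|_A^2dt\ls c_*Z^2,\label{v2}\\
\int|\kappa^{\frac12}n^*|_A^2dt\ls\min\big(K^{\frac13},(K/R)^{\frac23}\big)Z^2,\qquad\int|Y|_A^2dt\ls K^{\frac12}Z^2.\label{v3}
\end{gather}
For $t\le T$ and $y\in I$,
\begin{gather}
\big|\br k^{\frac\eta2}v_k(t,y)\big|_A+\big|\br k^\eta\|d^{1+2\eta}\pa_y\om_k^c\|_\rho\big|_A+\|d^{\frac12}\om^c\|_A\ls Z,\label{v4}\\
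\|d^2\pa_y\om^c\|_A\ls(\nu t)^{\frac{1-\eta}2}Z.\label{v5}
\end{gather}
\end{lemma}

\begin{proof}
{\bf Step 1.} Bounds for one mode.

Lemma \ref{lem:ell} gives $\|v^w_k\|_{L^\infty}\ls\br k^{-\eta}n_k$. Hence the slip of $\om^c_k$ is $O(\br k^{-\eta}n_k)$, and
\[
|v_k^{w,2}|\ls\br k^{-\eta}\min(1,|k|d)\,n_k .
\]
For $k\ne0$ we have $|k|h\le\min(1,\kappa_k)^{2/3}(\ga_k\tau)^{1/2}$. For $\frac18\le q\le\frac12$, the kernel $\tau^{-1}(\ga_k\tau)^qe^{-c_0\ga_k\tau}$ and its convolution with $|\N_k|$ are both $\ls\Gamma_k$. Thus \eqref{rep} and \eqref{U} give \eqref{v1}, as well as
\begin{equation}\label{Yc}
\|v_k^{c,2}\|_{1,k}\ls\min(1,\kappa_k)^{\frac12}n_k^* .
\end{equation}
Next we claim that
\begin{equation}\label{Yw}
\|v_k^{w,2}\|_{1,k}\ls n_k,\qquad\theta A_k^2\|v_k^{w,2}\|_{1,k}^2\ls\D_k .
\end{equation}
The first bound follows from \eqref{coercive} with $g=\Delta_k^{-1}w_k$. It implies the second when $\kappa_k\ge1$. When $\kappa_k\le1$, combine \eqref{coercive} with \eqref{dual0} for $l=0$, and use $|k|\ell_k^2\le\nu^{1/2}$.

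\smallskip
{\bf Step 2.} Integrals in time.

Let $\lambda_k=\theta\ga_k+K^{-1}{\bf1}_{t\le K}$. Then $\lambda_kA_k^2n_k^2\ls\D_k$ and $\lambda_k(t)\le(1+\ga_k\tau)\lambda_k(t-\tau)$. By \eqref{A1} and Young's inequality, convolution with $\Gamma_k$ is uniformly bounded on $L^2(A_k^2dt)$ and on $L^2(\lambda_kA_k^2dt)$. For $k\ne0$ we have $\nu^{1/3}\le\lambda_k$ and $\kappa_k\le\ga_k$. Together with \eqref{Yc} and \eqref{Yw}, this gives the first bound in \eqref{v2}.

The kernel $\tilde\Gamma_k=e^{c_0\ga_k\tau/8}\Gamma_k$ is decreasing and has bounded integral. Hence
\[
\int r_BA_k^2(\Gamma_k*n_k)^2dt\ls\int r_B\,\tilde\Gamma_k*(A_k^2n_k^2)\,dt\ls\int r_B^+A_k^2n_k^2\,dt .
\]
This gives the second bound in \eqref{v2}.

It suffices to prove the first bound in \eqref{v3} with $n$ in place of $n^*$. For $t\le K^{2/3}$, use $|\kappa^{1/2}n|_A^2\le Z\D^{1/2}$. For $t\ge K^{2/3}$, use $\kappa_k\le K^{1/3}\theta\ga_k$. This gives the factor $K^{1/3}$. The factor $(K/R)^{2/3}$ follows from $\kappa_k\le\theta\ga_k$ for $t\ge K$, and from
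\[
(R/K)^{\frac23}\kappa_k\le\kappa_k^2+(R/K)\min(1,\kappa_k)^{\frac12}\ls\nu k^2+r\mu_k\qquad(t\le K).
\]
For the second bound in \eqref{v3}, use \eqref{Yc} and \eqref{Yw}, splitting the integral at $t=K^{1/2}$.

\smallskip
{\bf Step 3.} Bounds at a fixed time.

By \eqref{A1} and $\ga_k\ge\nu\br k^2$, moving $A_k$ inside \eqref{rep} leaves a factor $e^{-c\br k^2h^2}$ in each kernel. Also,
\[
\br k^{-\frac\eta2}|k|h\,e^{-c\br k^2h^2}\ls h^{\frac\eta2}e^{-ch^2/2}.
\]
So by \eqref{Q3} and \eqref{U}, the corrector terms in \eqref{v4} are bounded by convolutions of $A_kn_k$ with kernels that do not depend on $k$. These kernels have the form $\tau^{-1}(z/h)e^{-cz/h}$, or $\tau^{-1}h^qe^{-ch^2}$ with a fixed $q>0$. Since $d\tau/\tau=2\,dh/h$, their integrals are bounded uniformly in $z$ and $\nu$. Minkowski's inequality gives \eqref{v4}. For \eqref{v5}, we integrate the kernel $\tau^{-1}h^{1-\eta}$ over $(0,t)$ only.
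\end{proof}

\section{Nonlinear stability}\label{sec:nl}

\subsection{Proof of Proposition \ref{prop:main}}
Let $\mathcal T_j=\int|\re(F^j,\varphi)_A|\,dt$. Lemma \ref{lem:F0} gives $\mathcal T_0\ls\e_4Z$. In the sums below $k=l+m$. We use \eqref{A1} and Young's inequality for sequences without further mention. We also use
\begin{equation}\label{m}
|m|\le2|l|+2|m|^{\frac12}|k|^{\frac12}.
\end{equation}

{\bf Step 1.} Transport by the approximate solution.

Write $\varphi={\bf1}_{t\le K}w+\varphi^\flat$, so that $\|\varphi_k^\flat\|_\rho\ls\theta n_k$. The function $Aw=\sum_kA_kw_ke^{ikx}$ is real, and $u^L$ is divergence free. Hence
\[
(F^1,w)_A=\sum_{l,m}A_k(A_k-A_m)\br{imu_l^{L,1}w_m+u_l^{L,2}w_m',w_k}_\rho-\frac1{4\pi}\int_\Omega u^{L,2}\rho'\,|Aw|^2 .
\]
By \eqref{A2}, \eqref{uL} and \eqref{ud}, for $t\le K$ this is
\[
\ls(K^{-1}+\nu^{\frac16})\e_2\,\mathsf p\,\|\pa_yw\|_AZ+R\e_3\,\mathsf p\,Z^2 .
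\]
Its integral over $t\le\min(K,T)$ is
\[
\ls\big((K^{-1}+\nu^{\frac16})\nu^{-\frac12}\e_2+R\e_3|\log\nu|^2\big)Z^2\ls c_*Z^2,
\]
where we used both $\e_2\le c_*K\nu^{1/2}$ and $\e_2\le c_*\nu^{1/3}$.

For $\varphi^\flat$, note that $\theta\br t^{-1}\le K^{-1}$ and $\theta\mathsf p\ls K^{-1}|\log\nu|$. By \eqref{uL} and \eqref{m},
\[
|(F^1,\varphi^\flat)_A|\ls\frac{\e_2}K\,\mathsf p\,\|\pa_yw\|_AZ+\e_3\,\mathsf p\,e_*^{-1}Z^2+\frac{\e_1|\log\nu|}{K\nu^{1/2}}\,|\kappa^{\frac12}n|_A^2 .
\]
The first two terms integrate to $O(c_*Z^2)$. By \eqref{v3}, the last one integrates to $O(c_*(R/K)^{1/3}|\log\nu|Z^2)$. In view of \eqref{RK}, we get $\mathcal T_1\ls c_*Z^2$.

\smallskip
{\bf Step 2.} Interaction with the interior wave.

We have
\[
F_k^2=v_k^2b''+\sum_l\big(ilv_m^1H_l+v_m^2H_l'\big)e^{-ilty}-\sum_lilt\,v_m^2H_le^{-ilty}.
\]
By \eqref{v1}, \eqref{v4} and \eqref{H}, the first two terms contribute
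\[
\ls\e_3\int\big(|n^*|_A^2+e_*^{-1}Z^2\big)dt\ls\e_3\nu^{-\frac13}Z^2 .
\]
In the last term $m\ne0$, that is, $l\ne k$. Lemma \ref{lem:sob} gives $\|v_m^2H_l\|_{1,k}\ls l^2\|H_l\|_{(1)}Y_m$. By \eqref{dual}, this term contributes
\[
\ls\e_3\int\frac t\theta\,e_*e^{-\nu^{1/3}t/2}\,\big(\theta^{\frac12}|Y|_A\big)\D^{\frac12}dt\ls\e_3\nu^{-\frac13}Z^2,
\]
since $t/\theta=\max(t,K)$ and $K\le\nu^{-1/3}$. Thus $\mathcal T_2\ls c_*Z^2$.

\smallskip
{\bf Step 3.} Interaction with the boundary layer.

Apply \eqref{v1} with $s=\eta$ and with $s=\frac12+\eta$. This gives
\begin{align*}
\|v_m^2\pa_y\om_l^B\|_\rho&\ls n_m^*\min\big(\|d^{\frac12}\pa_y\om_l^B\|_{L^2},\,|m|^{\frac12}\|d\pa_y\om_l^B\|_{L^2}\big)\\
&\ls\nu^{-\frac12}e_*^{-1}(S_{l,1/2}+S_{l,1/4})\min(1,\kappa_m)^{\frac12}n_m^* .
\end{align*}
By \eqref{ud} and \eqref{v1}, the norm $\|mu_l^{L,1}\om_m^c\|_\rho$ obeys the last bound too, up to an extra term $e_*^{-2}|l|^{1/2}\|f_l\|_{(1)}n_m^*$. Moreover,
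\[
\min(1,\kappa_m)^{\frac12}\le\mu_m/R\ls|l|^{\frac12}\mu_m^{\frac12}\mu_k^{\frac12}/R .
\]
By \eqref{v2}, the terms $v^2\pa_y\om^B$ and $u^{L,1}\pa_x\om^c$ therefore contribute
\[
\ls\int r_B|\mu^{\frac12}n^*|_A|\mu^{\frac12}n|_A\,dt+\e_3Z\int e_*^{-1}|n^*|_A\,dt\ls c_*Z^2 .
\]

Three terms remain. By \eqref{v4} and \eqref{S}, the term $v^1\pa_x\om^B$ contributes $O(\e_3\nu^{-\eta/2}Z^2)$. Since $|b|\ls\e_3d$, the term $b\pa_x\om^c$ contributes $\ls\e_3\int|n^*|_A^2dt\ls c_*Z^2$. Finally, we pair $d\,u^{L,2}\pa_y\om^c$ with $\varphi/d$. By \eqref{ud} and \eqref{v5}, this contributes
\[
\ls\nu^{-\frac12}\e_3\big\|\mathsf p\,(\nu t)^{\frac{1-\eta}2}\big\|_{L^2_t}Z^2\ls\e_3\nu^{-\frac\eta2}Z^2 .
\]
Thus $\mathcal T_3\ls c_*Z^2$.

\smallskip
{\bf Step 4.} The quadratic terms.

We have $|l|\|v_l^1\|_\rho\le Y_l$. By \eqref{m} and Lemma \ref{lem:sob},
\begin{align*}
|\br{imv_l^1w_m+v_l^2w_m',\varphi_k}_\rho|\ls{}&(\br l^{-\eta}+\br m^{-\eta})Y_l\|w_m\|_{1,m}n_k\\
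&+\int_I|v_l^1|\,|m|^{\frac12}|w_m|\,|k|^{\frac12}|\varphi_k|\,\rho\,dy .
\end{align*}
Apply Lemma \ref{lem:prod}, for each fixed $y$ in the last term. By \eqref{v3} and \eqref{v4}, the term $v\cdot\nabla w$ contributes
\[
\ls K^{\frac12}\nu^{-\frac12}Z\int\big(|Y|_A\D^{\frac12}+|\kappa^{\frac12}n|_A^2\big)dt\ls K^{\frac56}\nu^{-\frac12}Z^3 .
\]

For $v\cdot\nabla\om^c$, we first note that
\[
\|d^{-2\eta}v_l^2\|_{L^\infty}\ls\nu^{-\frac\eta2}\big(Y_l+\kappa_l^{\frac12}n_l^*\big).
\]
This follows from Lemma \ref{lem:sob} where $d\ge\nu^{1/2}$, and from \eqref{v1} with $s=\frac12+\eta$ where $d\le\nu^{1/2}$. Lemma \ref{lem:prod}, \eqref{v1} and \eqref{v4} then give
\[
\|d\,v\cdot\nabla\om^c\|_A\ls K^{\frac12}\nu^{-\frac\eta2}Z\big(|Y|_A+|\kappa^{\frac12}n^*|_A\big).
\]
Pairing with $\varphi/d$ and using \eqref{v3}, we conclude that $\mathcal T_4\ls K^{5/6}\nu^{-1/2-\eta}Z^3$.

\smallskip
{\bf Step 5.} Conclusion.

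By \eqref{energy} and the previous steps,
\[
Z^2\ls\e_4^2+\e_4Z+c_*Z^2+K^{\frac56}\nu^{-\frac12-\eta}Z^3,\qquad Z(0)\le\e_4 .
\]
For small $c_*$, the last condition in \eqref{small} and the continuity of $Z$ give $Z(T)\ls\e_4$ for all $T$.

For $k\ne0$ we have $A_k\gtrsim(1+|k|/K)^{1/2}e^{c_1\nu^{1/3}t}$, because $K\nu^{1/3}\le1$. By \eqref{v4} and \eqref{sumK},
\[
\|\bar v(t)\|_{L^\infty}+e^{c_1\nu^{1/3}t}\|v_{\ne}(t)\|_{L^\infty}\ls K^{\frac12}\e_4 .
\]
We also have $\|d(w_k+\om_k^c)\|_{L^2}\le n_k+\|d^{1/2}\om_k^c\|_\rho$, and $\|d^{1/2}v_k\|_{L^2}\ls Y_k$ for $k\ne0$. By \eqref{v3} and \eqref{v4}, the remainder thus contributes $O(K^{1/2}\e_4)$ to \eqref{main1}. Adding the bound for $b$ and the bounds \eqref{H} and \eqref{uL} completes the proof. \qed

\subsection{Proof of Theorem \ref{thm:G}}
Here constants may depend on $\sigma$ and $\lambda$. Take $R=\frac\lambda2\nu^{-\sigma/2}$ and $K=\nu^{-3/16}$. Then \eqref{RK} holds for small $\nu$. Let $f$ consist of the modes $1\le|l|\le\nu^{-1/2}$ of the initial vorticity. We have
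\[
\mu_k\le1+R\min(1,\kappa_k)^{\frac12}\le1+R\kappa_k^\sigma=1+\tfrac\lambda2|k|^\sigma .
\]
Hence $\e_1\le\e_2\le\e_3\ls\e$. The function $w_\ini$ contains only modes $|k|>\nu^{-1/2}$, so $\e_4\ls\nu^{1/3-\eta}\e$.

The first three conditions in \eqref{small} hold if $c$ is small. The fourth holds because $\frac23-\eta>\frac5{32}+\frac12+\eta$. Finally, $K^{1/2}\e_4\ls\nu^{1/5}\e$. Proposition \ref{prop:main} now gives the theorem. \qed

\subsection{Proof of Theorem \ref{thm:S}}
Take $R=10^{-3}|\log\nu|$, $N=\nu^{-1/40}$ and $K=RN$. Then \eqref{RK} holds for small $\nu$.

Let $\mathcal S$ be the Dirichlet Stokes operator on $\Omega$. Let $u^s$ be the spectral projection of $(u_\ini)_{\ne}$ onto $\{\mathcal S\le N^2\}$, and let $f$ be its vorticity. The operator $\mathcal S$ preserves each Fourier mode, and $\mathcal S\ge l^2$ on the mode $l$. So $f$ contains only modes $1\le|l|\le N$. The standard estimates $\|g\|_{H^{j+2}}\ls\|\mathcal Sg\|_{H^j}$ $(j=0,1)$ and $\|g\|_{H^1}\sim\|\mathcal S^{1/2}g\|_{L^2}$ give
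\[
\|f\|_{H^1}+\|w_\ini\|_{H^1}\ls\e,\qquad\|f\|_{H^2}\ls N\e,\qquad\|w_\ini\|_{L^2}\ls N^{-1}\e .
\]
For $|l|\le N$ we have $A_l^0\ls1$. By the Cauchy--Schwarz inequality in $l$,
\[
\e_1\ls\e,\qquad\e_2\ls N\e,\qquad\e_3\ls N^5\e=\nu^{-\frac18}\e .
\]
So the first three conditions in \eqref{small} hold if $c$ is small.

For all $k$ we have $e^{\mu_k}\le e^{2R}=\nu^{-0.002}$. Therefore
\[
\e_4\ls\nu^{-0.002}\big(N^{-1}+(KN)^{-\frac12}\big)\e+\nu^{\frac13-\eta-\frac18}\e\ls\nu^{0.023}\e .
\]
Since $0.023-\frac1{48}>\eta$, the fourth condition holds for small $\nu$. Since $0.023-\frac1{80}>\frac1{100}$, we have $K^{1/2}\e_4\ls\nu^{1/100}\e$. Proposition \ref{prop:main} again gives the theorem. \qed

\section{The Airy function and the proof of Proposition \ref{prop:corr}}\label{sec:airy}

Let $\mathcal A(\xi)=\int_{e^{i\pi/6}\xi}^\infty Ai(t)\,dt$ and $q=\mathcal A'/\mathcal A$. Then $\mathcal A'''=i\xi\mathcal A'$. We quote the following facts, which go back to Romanov \cite{Rom}; see \cite[Lemmas 8.1 and 8.2]{CLWZ} in the numbering of the arXiv version.

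\begin{lemma}\label{lem:rom}
There is $\delta_0>0$ such that $\mathcal A(\xi)\ne0$ and $\re q(\xi)\le-c\br\xi^{1/2}$ for $\im\xi\le\delta_0$. For each $\epsilon>0$,
\[
q(\xi)=-e^{i\pi/6}(\xi e^{i\pi/6})^{\frac12}+O(\xi^{-1})\qquad\text{as }\xi\to\infty,\quad|\arg(\xi e^{i\pi/6})|\le\pi-\epsilon .
\]
\end{lemma}

Cauchy's estimates then give $|q^{(i)}(\xi)|\ls\br\xi^{1/2-i}$ for $\im\xi\le\delta_0/2$ and $i\le4$.

\begin{proof}[Proof of Proposition \ref{prop:corr}]
For $k=0$, let $Q_0^\pm$ be the Poisson kernel of the heat equation on an interval:
\[
Q_0^\pm(\tau,z)=\sum_{j\in\Z}\frac{z+4j}{2\sqrt\pi\,\tau h}e^{-\frac{(z+4j)^2}{4h^2}}=\frac{\pi\nu}2\sum_{j\ge1}j\sin\frac{j\pi z}2\,e^{-\frac{\pi^2j^2h^2}4}.
\]
It vanishes at $z=0$. The first series gives \eqref{Q1} and \eqref{Q2} for $h\le1$, and the second gives them for $h\ge1$. By complex conjugation, it remains to treat $k\ge1$. We write $\ga=\ga_k$, $\ell=\ell_k$ and $\mathsf g=\mathsf g_k$.

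\smallskip
{\bf Step 1.} The profiles.

Take $c_0\le\min(\delta_0,1)/4$. For $\re s>-2c_0\ga$, put
\[
\xi=-i\,\frac{s+\nu k^2}{(\nu k^2)^{1/3}},\qquad\Lambda=\Big(\frac{\ga+|s|}\nu\Big)^{\frac12}.
\]
Then $\im\xi\le\delta_0/2$, $\Lambda\sim\ell^{-1}\br\xi^{1/2}$ and $\Lambda\ge k$. Define
\[
P^-(s,z)=\frac{\mathcal A(\xi+z/\ell)}{\mathcal A(\xi)}=\exp\int_0^{z/\ell}q(\xi+t)\,dt,\qquad P^+(s,z)=\overline{P^-(\bar s,z)}.
\]
The functions $e^{(s\mp ik)t}\pa_zP^\pm(s,z_\pm)$ solve the differential equation in \eqref{corr}.

For $X\ge0$ we have $\int_0^X\br{\xi+t}^{1/2}dt\gtrsim X\br\xi^{1/2}$. So Lemma \ref{lem:rom} gives $|P^\pm|\le e^{-c\Lambda z}$. Now differentiate the exponential and use $\br{\xi+t}^{\pm1}\ls\br\xi^{\pm1}\br t$. Powers of $\Lambda z$ are absorbed by the exponential, and we obtain
\begin{equation}\label{symbol}
|\pa_s^i\pa_z^jP^\pm|\ls\Lambda^j(\nu\Lambda^2)^{-i}e^{-c\Lambda z}\qquad(i\le3,\ j\le2).
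\end{equation}

{\bf Step 2.} The slip of the profiles.

By \eqref{slip}, the slip of $\pa_y[P^\pm(s,z_\pm)]$ at its own wall is
\[
\mathsf m^\pm=-\int_0^2\mathsf g\,\pa_zP^\pm dz=1+\int_0^2\mathsf g'P^\pm dz .
\]
The function $-\mathsf g'$ is a probability density on $(0,2)$, and it is bounded by $Ck$. It gives mass $\mathsf g(1/k)\ge c$ to $\{z\ge1/k\}$. Since $|P^\pm|\le e^{-ckz}$, it follows that $|\mathsf m^\pm|\ge c$. Moreover,
\begin{equation}\label{mm}
|\pa_s^i(1/\mathsf m^\pm-1)|\ls k\Lambda^{-1}(\nu\Lambda^2)^{-i}.
\end{equation}
Thus $\hat Q^\pm=P^\pm/\mathsf m^\pm$ also satisfies \eqref{symbol}. It produces the slip $1$ at its own wall, and the slip
\[
\mathsf e^\pm=\int_0^2\mathsf g(2-z)\,\pa_z\hat Q^\pm dz
\]
at the opposite wall. For $z\le1$ we have $\mathsf g(2-z)\ls z/k$, and $\mathsf g\le1$ everywhere. Hence
\begin{equation}\label{ee}
|\pa_s^i\mathsf e^\pm|\ls(k\Lambda)^{-1}(\nu\Lambda^2)^{-i}.
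\end{equation}

{\bf Step 3.} Inversion of the Laplace transform.

Let $\Psi$ be analytic in $\re s>-2c_0\ga$, with $|\pa_s^i\Psi|\ls\Lambda^j(\nu\Lambda^2)^{-i}e^{-c\Lambda z}$ for $i\le3$. Assume that either $z>0$ and $0\le j\le2$, or $z=0$ and $j=-1$. Put
\begin{equation}\label{inv}
\check\Psi(\tau)=-\frac1{2\pi i\tau^3}\int e^{s\tau}\pa_s^3\Psi\,ds,
\end{equation}
where the integral is over a vertical line. On the line $\re s=\tau^{-1}-2c_0\ga$ we have $\nu\Lambda^2\gtrsim\tau^{-1}+|\im s|$. Therefore
\[
|\check\Psi(\tau)|\ls\tau^{-1}h^{-j}e^{-cz/h}e^{-2c_0\ga\tau}.
\]
The Laplace transform of $\check\Psi$ is $\Psi$, since the two have the same third derivative and both vanish as $s\to+\infty$.

Applying this to $\hat Q^\pm$ defines $Q_k^\pm$ and proves \eqref{Q1}. The bound \eqref{Q4} is \eqref{symbol} for $\hat Q^\pm$ at $s=0$. Formula \eqref{inv} for $Q_k^\pm$ is continuous up to $z=0$, where \eqref{mm} gives $|Q_k^\pm(\tau,0)|\ls\tau^{-1}khe^{-2c_0\ga\tau}$. Combining this with \eqref{Q1} for $j=1$ gives \eqref{Q2} when $z\le h$. When $z\ge h$, \eqref{Q2} follows from \eqref{Q1} for $j=0$.

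By \eqref{ee}, we have $|\check{\mathsf e}^\pm|\ls k^{-1}\nu^{1/2}\tau^{-1/2}e^{-2c_0\ga\tau}$. The slip conditions for \eqref{rep} read
\[
\alpha^\pm+(e^{\pm ik\tau}\check{\mathsf e}^\mp)*\alpha^\mp=a^\pm .
\]
This Volterra system is solved by its Neumann series. We get $\alpha=a+\N_k*a$, where
\[
|\N_k|\le k^{-1}e^{-2c_0\ga\tau}\sum_{j\ge1}\frac{(C\nu)^{j/2}\tau^{j/2-1}}{\Gamma(j/2)}\ls k^{-1}\tau^{-1}h\,e^{(C\nu-2c_0\ga)\tau}.
\]
Here $\Gamma$ is Euler's function. Since $\ga\ge\nu^{1/3}$, this proves \eqref{Q3} for small $\nu$.

\smallskip
{\bf Step 4.} The representation.

Suppose first that $a$ is smooth and compactly supported in $(0,\infty)$. Its Laplace transform decays rapidly, so \eqref{rep} gives a smooth solution of \eqref{corr}.

Now let $\varpi\in C_tL^2$ be any solution. Mollify it in time with a kernel supported in $(0,\epsilon)$. On a bounded time interval, the difference between the mollified solution and the one given by \eqref{rep} has zero data and zero slip. Its velocity $U$ satisfies the usual energy inequality $\frac d{dt}\|U\|_{L^2}^2\le\|U\|_{L^2}^2$, so it vanishes. Letting $\epsilon\to0$ at fixed $y\in I$ proves \eqref{rep}.

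Finally, subtracting $\tilde\alpha(t)$ as in \eqref{diff} bounds the $C_tL^\infty$ norm of $\pa_y\Pi$ on bounded intervals by a multiple of $\|a\|_{C^{3/4}}$. If $a$ is locally Lipschitz and $a(0)=0$, its mollifications converge locally in $C^{3/4}$. This gives the existence statement.
\end{proof}

\section{Appendix}

\begin{lemma}\label{lem:sob}
For $g\in H_0^1(I)$,
\[
\|d^{-\eta}g\|_{L^\infty}+\br k^\eta\|g\|_{L^\infty}\ls\|g\|_{1,k}.
\]
If also $g\in H^2(I)$, then
\begin{equation}\label{coercive}
-\re\br{\Delta_kg,g}_\rho\ge c\|g\|_{1,k}^2 .
\end{equation}
\end{lemma}

\begin{proof}
Integrating $g'$ from the nearest wall gives $|g|\ls d^\eta\|g'\|_\rho$. Also,
\[
\rho|g|^2\ls\|\rho^{\frac12}g\|_{L^2}\|(\rho^{\frac12}g)'\|_{L^2}\ls\br k^{-1}\|g\|_{1,k}^2 .
\]
To bound $\|g\|_{L^\infty}$, use the first inequality where $d\le\br k^{-1}$ and the second elsewhere.

The left side of \eqref{coercive} equals $\|g'\|_\rho^2+k^2\|g\|_\rho^2-\frac12\int\rho''|g|^2dy$. Since $y^2+d=1$,
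\[
-\rho''=(1-2\eta)(8\eta y^2+2d)\rho/d^2\ge c\rho/d^2 .\qedhere
\]
\end{proof}

The Green function of $\Delta_k$ is
\[
G(y,y')=-\frac{\sinh k(1-\max(y,y'))\,\sinh k(1+\min(y,y'))}{k\sinh2k},
\]
with the obvious limit at $k=0$. For $y\ne y'$ and $i+j\le2$, it satisfies
\begin{equation}\label{green}
|\pa_y^i\pa_{y'}^jG|\ls\br k^{i+j-1}e^{-|k||y-y'|}.
\end{equation}

\begin{lemma}\label{lem:ell}
Let $\psi=\Delta_k^{-1}g$. Then $\|(\psi',k\psi)\|_{L^\infty}\ls\br k^{-\eta}\|g\|_\rho$. If $k\ne0$ and $g=\Pi'$, then
\[
|\psi'-\Pi|+|k\psi|\ls|k|\int_Ie^{-|k||y-y'|}|\Pi(y')|\,dy',\qquad\|\psi\|_{1,k}\ls\|\Pi\|_\rho .
\]
\end{lemma}

\begin{proof}
The first bound follows from \eqref{green} and $\int_Ie^{-2|k||y-y'|}\rho(y')^{-1}dy'\ls\br k^{-2\eta}$. The second follows from $\psi=-\int\pa_{y'}G\,\Pi\,dy'$, in which the jump of $\pa_{y'}G$ produces the term $\Pi$ in $\psi'$. The third follows from \eqref{coercive} and $|\br{\Pi',\psi}_\rho|\ls\|\Pi\|_\rho\|\psi\|_{1,k}$.
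\end{proof}

\begin{lemma}\label{lem:prod}
Let $\mathsf x,\mathsf y$ be nonnegative sequences, and put $\mathsf z_k=\sum_{l+m=k}\br l^{-\eta/2}\mathsf x_l\mathsf y_m$. Then $|\mathsf z|_A\ls K^{1/2}|\mathsf x|_A|\mathsf y|_A$.
\end{lemma}

\begin{proof}
The exponential factor in $A_k$ is submultiplicative, so we may assume $A_k=(1+|k|/K)^{1/2}$. If $|l|\le|m|$, then $A_k\ls A_m$. If $|l|\ge|m|$, then $A_k\br l^{-\eta/2}\ls A_l\br m^{-\eta/2}$. The claim follows from Young's inequality, the Cauchy--Schwarz inequality, and
\begin{equation}\label{sumK}
\sum_k\br k^{-\eta}(1+|k|/K)^{-1}\ls K .\qedhere
\end{equation}
\end{proof}

\begin{thebibliography}{99}

\bibitem{BGM} J. Bedrossian, P. Germain and N. Masmoudi, {\it On the stability threshold for the 3D Couette flow in Sobolev regularity}, Ann. of Math. 185 (2017).

\bibitem{BH} J. Bedrossian and S. He, {\it Inviscid damping and enhanced dissipation of the boundary layer for 2D Navier--Stokes linearized around Couette flow in a channel}, arXiv:1909.07230.

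\bibitem{BHILW} J. Bedrossian, S. He, S. Iyer, L. Li and F. Wang, {\it Stability threshold of close-to-Couette shear flows with no-slip boundary conditions in 2D}, arXiv:2510.16378.

\bibitem{BHIW} J. Bedrossian, S. He, S. Iyer and F. Wang, {\it Uniform inviscid damping and inviscid limit of the 2D Navier--Stokes equation with Navier boundary conditions}, arXiv:2405.19249.

\bibitem{BMV} J. Bedrossian, N. Masmoudi and V. Vicol, {\it Enhanced dissipation and inviscid damping in the inviscid limit of the Navier--Stokes equations near the two dimensional Couette flow}, Arch. Ration. Mech. Anal. 219 (2016).

\bibitem{BVW} J. Bedrossian, V. Vicol and F. Wang, {\it The Sobolev stability threshold for 2D shear flows near Couette}, J. Nonlinear Sci. 28 (2018).

\bibitem{BGMZ} D. Bian, E. Grenier, N. Masmoudi and W. Zhao, {\it Boundary driven instabilities of Couette flows}, Comm. Math. Phys. (2025); arXiv:2409.00307.

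\bibitem{CLWZ} Q. Chen, T. Li, D. Wei and Z. Zhang, {\it Transition threshold for the 2-D Couette flow in a finite channel}, Arch. Ration. Mech. Anal. 238 (2020); arXiv:1808.08736.

\bibitem{CLM} Q. Chen, Z. Li and C. Miao, {\it Quantitative stability for the 2D Couette flow on the infinite channel with non-slip boundary condition}, arXiv:2510.18376.

\bibitem{GMM} D. G\'erard-Varet, Y. Maekawa and N. Masmoudi, {\it Gevrey stability of Prandtl expansions for 2-dimensional Navier--Stokes flows}, Duke Math. J. 167 (2018).

\bibitem{HNZ} S. He, B. Niu and W. Zhao, {\it Couette flow with Robin boundary condition (I): the viscosity-independent friction}, arXiv:2607.17468.

\bibitem{LMZ} H. Li, N. Masmoudi and W. Zhao, {\it Asymptotic stability of two-dimensional Couette flow in a viscous fluid}, arXiv:2208.14898.

\bibitem{LSZ} Z. Li, S. Shen and Z. Zhang, {\it Asymptotic stability threshold of the 2-D monotone shear flow with no-slip boundary condition}, arXiv:2603.01797.

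\bibitem{MZ} N. Masmoudi and W. Zhao, {\it Stability threshold of two-dimensional Couette flow in Sobolev spaces}, Ann. Inst. H. Poincar\'e C Anal. Non Lin\'eaire 39 (2022), 245--325.

\bibitem{Rom} V. A. Romanov, {\it Stability of plane-parallel Couette flow}, Funct. Anal. Appl. 7 (1973).

\bibitem{TTRD} L. N. Trefethen, A. E. Trefethen, S. C. Reddy and T. A. Driscoll, {\it Hydrodynamic stability without eigenvalues}, Science 261 (1993).

\bibitem{WZ1} D. Wei and Z. Zhang, {\it Nonlinear enhanced dissipation and inviscid damping for the 2D Couette flow}, Tunis. J. Math. 5 (2023).

\bibitem{WZ2} D. Wei and Z. Zhang, {\it Asymptotic stability threshold of the 2D Couette flow in a finite channel}, Ann. Inst. H. Poincar\'e C Anal. Non Lin\'eaire 43 (2026), 501--540.

\end{thebibliography}

\end{document}
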